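\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Cx}{\mathbb{C}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\la}{\lambda}
\newcommand{\w}{\omega}
\DeclareMathOperator{\Sh}{Sh}
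\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\soc}{soc}

\title{Monoidal categorification without symmetrisability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the coordinate ring of a unipotent subgroup $N(w)$ of an arbitrary Kac-Moody group is a cluster algebra whose cluster monomials are characters of simple modules over KLR algebras. The Cartan matrix need not be symmetrisable, so these algebras need not be graded. The proof folds a theorem of Kang, Kashiwara, Kim and Oh along an infinite tree.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Let $A$ be a generalised Cartan matrix and let $w$ be an element of its Weyl group. The real roots inverted by $w^{-1}$ determine a finite dimensional unipotent group $N(w)$. Its coordinate ring is a cluster algebra when $A$ is symmetric \cite{gls}, and more generally when $A$ is symmetrisable \cite{gy}.

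A monoidal categorification of a cluster algebra \cite{hl} realises it as the Grothendieck ring of an abelian monoidal category, in such a way that all cluster monomials are classes of simple objects. For symmetric $A$, Kang, Kashiwara, Kim and Oh \cite{kkko} obtained one for $N(w)$ from modules over Khovanov-Lauda-Rouquier (KLR) algebras. For symmetrisable $A$, McNamara \cite{mcn} and Qin \cite{qin} showed that cluster monomials belong to the dual canonical basis, the former by mutating the seeds of \cite{kkko} along the orbits of a diagram automorphism. For work on cluster structures and KLR algebras of symmetrisable type, see \cite{kkop} and the recent preprint \cite{qin2}.

The question makes sense for every $A$. Rouquier \cite{rouquier} defined KLR algebras for arbitrary generalised Cartan matrices, and the exchange matrices of Fomin and Zelevinsky \cite{fz1} are only required to be sign-skew-symmetric. The methods above, however, depend on a symmetrising matrix. It provides the quantum group, the grading on the KLR algebras and the degrees of $R$-matrices, and folding a finite diagram always produces one. Without it, one must even prove that the exchange matrix can be mutated indefinitely.

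We settle the question for all $A$. The notation is explained in \S\S\ref{sec:minors}--\ref{sec:cluster}.

\begin{theorem}\label{main}
Let $A$ be any generalised Cartan matrix and let $\ii$ be a reduced word for $w$. Take any KLR algebras of type $A$ over an algebraically closed field of any characteristic.
\begin{enumerate}
\item The matrix $B(\ii)$ is totally sign-skew-symmetric. The ring $\Z[N(w)]$ is both the cluster algebra and the upper cluster algebra of the initial seed of $\ii$.
\item Every cluster monomial is the character of a simple module.
\item The character map is an isomorphism $K_0(\CC_w)\cong\Z[N(w)]$.
\end{enumerate}
\end{theorem}

Our contribution is the non-symmetrisable case, although the proof treats all $A$ together. As far as we know, these are the first monoidal categorifications of cluster algebras that are not skew-symmetrisable. Every acyclic sign-skew-symmetric matrix occurs among them (Corollary \ref{acyclic}).

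The closest earlier result outside the symmetrisable setting is due to Huang and Li \cite{huangli}. They unfolded acyclic sign-skew-symmetric matrices to infinite quivers and deduced that they are totally sign-skew-symmetric, answering a question from \cite{bfz}. Part (1) of Theorem \ref{main} extends this to the matrices $B(\ii)$. Positive bases for totally sign-skew-symmetric matrices have been studied by Li and Pan \cite{lipan} using Newton polytopes.

Like Huang and Li, we unfold to a tree $\TT$. Two things are then needed. The first is a way to produce modules of type $A$ from modules of type $\TT$. In \S\ref{sec:special} we deform the KLR algebra until a given finite subtree appears in its spectrum, use Webster's unfurling \cite{webster}, and specialise. The second is that folding commutes with mutation. The automorphism group of $\TT$ is in general infinite, but a failure of this property would be witnessed by a single automorphism, which can be chosen to be an involution or a translation. This reduces the problem to finite cyclic groups, where Demonet's method \cite{demonet} applies. This occupies \S\S\ref{sec:unfolded}--\ref{sec:mutation}.

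Together these show that every cluster monomial is the character of some module. In the last three sections we identify the cluster algebra, and deduce from unique factorisation that these modules are simple.

\section{Generalised minors}\label{sec:minors}

Let $A=(a_{ij})_{i,j\in I}$ with $I$ finite and totally ordered. Choose a realisation with simple roots $\alpha_i$, simple coroots $h_i$ and fundamental weights $\w_i$, so that $\langle h_i,\alpha_j\rangle=a_{ij}$. Let $W$ be the Weyl group. Let $\g$ be the complex Kac-Moody algebra defined by the Chevalley and Serre relations, and let $\n$ be the subalgebra generated by the $f_i$. For a dominant weight $\la$,
\[
V(\la)=U(\n)\Big/\sum_{j\in I}U(\n)f_j^{\langle h_j,\la\rangle+1}
\]
is the maximal integrable $\g$-module of highest weight $\la$. We refer to \cite[Chapters 1 and 2]{kumar} for this material, which does not need symmetrisability.

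Let $\Sh(I)$ be the complex vector space with basis the words $[\jj]=[j_1,\ldots,j_n]$ in $I$, with the shuffle product. It is graded by $\N I$, which we identify with the positive root cone. It is a polynomial ring on homogeneous generators \cite{radford}. We regard it as the graded dual of the free algebra on the $f_i$, with the words dual to the monomials $f_\jj=f_{j_n}\cdots f_{j_1}$.

Let $\partial_i$ be the operator which deletes the last letter of a word if that letter is $i$, and kills all other words. It is a derivation of $\Sh(I)$. We write $\partial_i^{(c)}=\partial_i^c/c!$ and $f_i^{(c)}=f_i^c/c!$.

For $\mu\in W\la$, the space $V(\la)_\mu$ is one-dimensional. We choose basis vectors $v_\mu$ so that $v_{s_i\mu}=f_i^{(c)}v_\mu$ whenever $c=\langle h_i,\mu\rangle\geq 0$.

\begin{definition}
For $\mu,\eta\in W\la$, the generalised minor is $D(\mu,\eta)=\sum_\jj d_\jj[\jj]$, where $\jj$ runs over the words of degree $\eta-\mu$ and $f_\jj v_\eta=d_\jj v_\mu$.
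\end{definition}

If $\langle h_i,\mu\rangle=-c\leq 0$, then $\mu+(c+1)\alpha_i$ is not a weight of $V(\la)$, and so
\begin{equation}\label{eq:strip}
\partial_i^{(c)}D(\mu,\la)=D(s_i\mu,\la),\qquad \partial_i^{c+1}D(\mu,\la)=0.
\end{equation}

Fix a reduced word $\ii=(i_1,\ldots,i_m)$ for $w$ and put $w_t=s_{i_1}\cdots s_{i_t}$. For $0\leq a\leq b\leq m$ and $j\in I$, define
\[
\Delta_j(a,b)=D(w_b\w_j,w_a\w_j).
\]
For $1\leq t\leq m$, the element $E_t=\Delta_{i_t}(t-1,t)$ has degree $\beta_t=w_{t-1}\alpha_{i_t}$. We set
\[
\Z[N(w)]=\Z[E_1,\ldots,E_m]\subset\Sh(I).
\]

\begin{lemma}\label{generators}
The elements $E_1,\ldots,E_m$ are part of a set of polynomial generators of $\Sh(I)$.
\end{lemma}

\begin{proof}
It is enough to show that they are linearly independent modulo products of elements of positive degree. Their degrees are distinct, and such products vanish on Lie polynomials in the $f_i$. Since $f_{i_t}v_{\w_{i_t}}\neq0$, Weyl group invariance shows that a root vector of weight $-\beta_t$ does not kill $v_{w_{t-1}\w_{i_t}}$. Thus $E_t$ is nonzero on a Lie polynomial.
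\end{proof}

The same argument shows that the $E_t$ restrict to coordinates on the group $N(w)$ with Lie algebra $\bigoplus_t\g_{-\beta_t}$, which explains the notation.

\section{KLR algebras}\label{sec:klr}

Let $k$ be an algebraically closed field. Choose $Q_{ij}\in k[u,v]$ with $Q_{ii}=0$, $Q_{ij}(u,v)=Q_{ji}(v,u)$ and
\begin{equation}\label{eq:Q}
Q_{ij}(u,0)\in k^\times u^{-a_{ij}}\qquad(i\neq j).
\end{equation}
For instance, we may take $Q_{ij}=u^{-a_{ij}}+v^{-a_{ji}}$ when $a_{ij}<0$ and $Q_{ij}=1$ when $a_{ij}=0$. When $A$ is symmetrisable, all the usual homogeneous parameters satisfy \eqref{eq:Q}.

\begin{definition}
Let $\nu\in\N I$ have height $n$. The KLR algebra $R(\nu)$ is generated by orthogonal idempotents $e(\jj)$ with sum $1$, indexed by the words of degree $\nu$, together with $y_1,\ldots,y_n$ and $\tau_1,\ldots,\tau_{n-1}$. The $y_l$ commute with each other and with the $e(\jj)$, and
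\begin{align*}
\tau_re(\jj)&=e(s_r\jj)\tau_r,\qquad \tau_r\tau_l=\tau_l\tau_r\quad(|r-l|>1),\\
\tau_r^2e(\jj)&=Q_{j_rj_{r+1}}(y_r,y_{r+1})e(\jj),\\
(\tau_ry_l-y_{s_r(l)}\tau_r)e(\jj)&=\delta_{j_r,j_{r+1}}(\delta_{l,r+1}-\delta_{l,r})e(\jj).
\end{align*}
Finally $(\tau_{r+1}\tau_r\tau_{r+1}-\tau_r\tau_{r+1}\tau_r)e(\jj)$ is equal to
\[
\delta_{j_r,j_{r+2}}\frac{Q_{j_rj_{r+1}}(y_r,y_{r+1})-Q_{j_rj_{r+1}}(y_{r+2},y_{r+1})}{y_r-y_{r+2}}e(\jj).
\]
\end{definition}

This definition makes sense over any commutative ring and without \eqref{eq:Q}. In that generality $R(\nu)$ has the usual basis $\tau_\sigma y_1^{c_1}\cdots y_n^{c_n}e(\jj)$, with $\sigma\in S_n$ \cite[Theorem 3.7]{rouquier}.

Unless we say otherwise, modules are finite dimensional and the $y_l$ act nilpotently on them. The character of $M$ is
\[
\ch M=\sum_\jj\dim(e(\jj)M)\,[\jj]\in\Sh(I).
\]
By the basis theorem, the induction product $M\circ N$ is exact in each variable, and $\ch(M\circ N)=\ch M\cdot\ch N$. We call an element of $\Sh(I)$ \emph{effective} if it is the character of a module.

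The next lemma is standard in the graded setting \cite{kl1,kl2}. We check that the grading is not needed.

\begin{lemma}\label{characters}
\begin{enumerate}
\item If $z$ is effective, so is $\partial_i^{(c)}z$.
\item The characters of the simple modules are linearly independent.
\item Every character vanishes on the ideal generated by the Serre relations, and so is a linear form on $U(\n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e_c$ be the sum of the $e(\jj)$ over the words ending in $i^c$. Then $e_cM$ is a module over $R(\nu-c\alpha_i)\otimes R(c\alpha_i)$. The nil Hecke algebra $R(c\alpha_i)$ is a matrix algebra of size $c!$ over the ring of symmetric polynomials. Applying one of its primitive idempotents proves (1). We also see that it has a unique simple module $L(i^c)$, which has dimension $c!$.

Let $L$ be simple and let $c=\varepsilon_i(L)$ be maximal with $e_cL\neq0$. Choose a simple submodule $N\otimes L(i^c)$ of $e_cL$. Then $\varepsilon_i(N)=0$, and $L$ is a quotient of $N\circ L(i^c)$ by adjunction. Comparing characters gives $e_c(N\circ L(i^c))=N\otimes L(i^c)$. Hence $\partial_i^{(c)}\ch L=\ch N$. Moreover $N$ and $c$ determine $L$, as the only composition factor of $N\circ L(i^c)$ not killed by $e_c$. Given a nontrivial linear relation between simple characters of positive height, choose $i$ such that the maximum $c$ of $\varepsilon_i$ on the modules involved is positive. Applying $\partial_i^{(c)}$ gives a nontrivial relation of smaller height. This proves (2).

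For (3), restriction to consecutive strands reduces us to a simple module over $R((1-a_{ij})\alpha_i+\alpha_j)$. The dot on the unique strand of colour $j$ is central and nilpotent, so it acts by zero. The quotient by this dot depends only on $Q_{ij}(u,0)$. After rescaling the crossings, it is therefore a quotient of the algebra attached in \cite{kl2} to the rank two submatrix on $\{i,j\}$, which is symmetrisable. The isomorphism of projective modules which categorifies the Serre relation in \cite{kl2} now gives the result.
\end{proof}

We will see that each $E_t$ is the character of a simple module $L_t$. Let $\CC_w$ be the smallest full subcategory of modules which contains the unit object and the $L_t$, and is closed under induction products, subquotients and extensions.

\section{Cluster algebras}\label{sec:cluster}

An exchange matrix is an integer matrix $B=(b_{st})$ whose rows are indexed by a set of vertices and whose columns are indexed by the subset of mutable vertices. The other vertices are frozen. It is \emph{sign-skew-symmetric} if, for mutable $s$ and $t$, the entries $b_{st}$ and $b_{ts}$ are both zero or have opposite signs. Write $[c]_+=\max(c,0)$. Mutation at $t$ changes the signs in row and column $t$, and replaces every other entry $b_{pq}$ by
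\begin{equation}\label{eq:matrixmutation}
b_{pq}+[b_{pt}]_+[b_{tq}]_+-[-b_{pt}]_+[-b_{tq}]_+.
\end{equation}
We call $B$ \emph{totally sign-skew-symmetric} if it stays sign-skew-symmetric under all sequences of mutations.

A seed $\Sigma$ consists of such a matrix and algebraically independent elements $X_s$ of a field, its cluster. Mutation at $t$ replaces $X_t$ by the element $X_t'$ with
\begin{equation}\label{eq:exchange}
X_tX_t'=\prod_sX_s^{[b_{st}]_+}+\prod_sX_s^{[-b_{st}]_+}.
\end{equation}
The cluster algebra is the ring generated by the clusters of all seeds obtained by repeated mutation, and a cluster monomial is a product of elements of one cluster. Let $\LL(\Sigma)$ be the ring generated by the cluster of $\Sigma$ and the inverses of its mutable variables. The upper cluster algebra is the intersection of these rings over all seeds. We never invert frozen variables. The Laurent phenomenon \cite{fz1}, \cite[Proposition 11.2]{fz2} says that every cluster variable lies in every $\LL(\Sigma)$. We shall only use it for skew-symmetric matrices.

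For $1\leq t\leq m$, let $t^+$ be the least $s>t$ with $i_s=i_t$, or $m+1$ if there is none. Declare $t$ mutable if $t^+\leq m$. The matrix $B(\ii)$ is given by
\begin{equation}\label{eq:Bi}
b_{st}=\begin{cases}
1&\text{if }s=t^+,\\
-1&\text{if }s^+=t,\\
-a_{i_si_t}&\text{if }s<t<s^+<t^+,\\
a_{i_si_t}&\text{if }t<s<t^+<s^+,\\
0&\text{otherwise}.
\end{cases}
\end{equation}
The \emph{initial seed} of $\ii$ consists of $B(\ii)$ and the minors $\Delta_{i_t}(0,t)$. That this is a seed is part of Theorem \ref{main}.

\section{Covering graphs}\label{sec:cover}

Adjoining a node $0$ with $a_{0j}=a_{j0}=-2$ for all $j\in I$ changes none of the objects in Theorem \ref{main}. We may therefore assume that $A$ is indecomposable.

\begin{definition}
A covering graph is a nonempty simple graph $\Gamma$ with a colouring $\pi\colon\Gamma\to I$ of its vertices, such that adjacent vertices have different colours and, for $i\neq j$, every vertex of colour $j$ has exactly $-a_{ij}$ neighbours of colour $i$.
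\end{definition}

Automorphisms will always preserve colours. Starting from one vertex and repeatedly attaching the missing neighbours gives a covering graph $\TT$ which is a tree. In the same way, any colour preserving isomorphism between finite subtrees of $\TT$ extends to an automorphism. In particular $\Aut(\TT)$ is transitive on the vertices of each colour.

If a covering graph is finite, with $n_i$ vertices of colour $i$, then counting edges gives $a_{ij}n_j=a_{ji}n_i$. So all covering graphs are infinite when $A$ is not symmetrisable.

A \emph{translation} of $\TT$ is an automorphism which shifts some bi-infinite geodesic by a positive distance. Its $n$-th power moves every vertex a distance at least $|n|$.

\begin{lemma}\label{oneaut}
Let $x\neq x'$ be vertices of $\TT$ of the same colour. Then $x'=gx$ for an automorphism $g$ which is an involution or a translation.
\end{lemma}

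\begin{proof}
Let $x=x_0,\ldots,x_l=x'$ be the geodesic and put $c_s=\pi(x_s)$.

Suppose $c_s=c_{l-s}$ for all $s$. Then $l$ is even, and there is an automorphism $g_0$ with $g_0x_s=x_{l-s}$ for $s\leq l/2$. It maps the component of $\TT\setminus\{x_{l/2}\}$ containing $x$ onto the one containing $x'$. Let $g$ be $g_0$ on the first component, $g_0^{-1}$ on the second, and the identity elsewhere.

Otherwise there is $r\geq0$ with $c_s=c_{l-s}$ for $s\leq r$ and $c_{r+1}\neq c_{l-r-1}$. Then $r+1<l-r-1$. Choose $g$ with $gx_s=x_{l-s}$ for $s\leq r$. Since $gx_{r+1}$ and $x_{l-r-1}$ have different colours, they are different vertices. Hence the images of the path $x_r,\ldots,x_{l-r}$ under the powers of $g$ fit together without backtracking, and $g$ shifts the resulting geodesic.
\end{proof}

A covering graph $\Gamma$ is a simply laced Dynkin diagram, possibly infinite. Taking unions over finite subdiagrams, we obtain its Kac-Moody algebra, its irreducible modules $V(\w_x)$, its shuffle algebra $\Sh(\Gamma)$ and its generalised minors. Recolouring words defines a ring homomorphism
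\[
\pi_*\colon\Sh(\Gamma)\to\Sh(I),
\]
which is invariant under $\Aut(\Gamma)$.

The reflections $s_y$ with $\pi(y)=i$ commute. On any integer combination of the $\w_x$ and $\alpha_x$, only finitely many of them act nontrivially, so their product $\tilde s_i$ is defined. Extend $\pi$ linearly by $\w_x\mapsto\w_{\pi(x)}$ and $\alpha_x\mapsto\alpha_{\pi(x)}$. The definition of a covering graph gives
\begin{equation}\label{eq:pairing}
\sum_{\pi(y)=i}\langle h_y,\mu\rangle=\langle h_i,\pi(\mu)\rangle,\qquad\text{hence}\qquad \pi\tilde s_i=s_i\pi.
\end{equation}
Put $\tilde w_t=\tilde s_{i_1}\cdots\tilde s_{i_t}$ and $\Delta_x(a,b)=D(\tilde w_b\w_x,\tilde w_a\w_x)\in\Sh(\Gamma)$.

\begin{lemma}\label{pushminors}
We have $\pi_*\Delta_x(a,b)=\Delta_{\pi(x)}(a,b)$.
\end{lemma}

\begin{proof}
Each vector of $V(\w_x)$ is killed by all but finitely many $e_y$, $f_y$ and $h_y$. We can therefore define operators $e_i$, $f_i$ and $h_i$ by summing over the vertices of colour $i$. They satisfy the Chevalley relations by \eqref{eq:pairing}. They also satisfy the Serre relations. Indeed if $\pi(z)=j$, then the operators $\operatorname{ad}f_y$ with $\pi(y)=i$ commute, their squares kill $f_z$, and all but $-a_{ij}$ of them kill $f_z$. The same holds for the $e_y$. Thus the highest weight vector generates a quotient of the $\g$-module $V(\w_{\pi(x)})$.

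Suppose that the image of an extremal vector $v_\mu$ is an extremal vector $v_{\tilde\mu}$ of $V(\w_x)$, and that $c=\langle h_i,\mu\rangle\geq0$. Then $e_iv_{\tilde\mu}=0$. The summands $e_yv_{\tilde\mu}$ have different weights, so they all vanish. The integers $c_y=\langle h_y,\tilde\mu\rangle$ are therefore nonnegative, and their sum is $c$. Hence
\[
f_i^{(c)}v_{\tilde\mu}=\prod_{\pi(y)=i}f_y^{(c_y)}v_{\tilde\mu}=v_{\tilde s_i\tilde\mu}.
\]
By induction, every extremal vector maps to an extremal vector, compatibly with $s_i$ and $\tilde s_i$. So $v_{w_t\w_{\pi(x)}}$ maps to $v_{\tilde w_t\w_x}$ for all $t$. The lemma follows because $f_\jj$ acts as the sum of the $f_\xx$ with $\pi(\xx)=\jj$.
\end{proof}

\section{Specialisation}\label{sec:special}

Choose an algebraically closed field $K$ of characteristic zero with a nontrivial valuation whose residue field is $k$. For example, take an algebraic closure of $k((t))$ or of the fraction field of the Witt vectors of $k$, according to the characteristic. Let $\OO$ be the valuation ring and $\m$ its maximal ideal.

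For a finite subtree $S\subset\TT$ and $x\neq y$ in $S$, put $p_{xy}(z,z')=z-z'$ if $x$ and $y$ are adjacent and $\pi(x)<\pi(y)$, and $p_{xy}=1$ otherwise. Let $R_S$ denote the KLR algebras over $K$ with vertex set $S$ and parameters $p_{xy}(z,z')p_{yx}(z',z)$. These are the usual symmetric KLR algebras of the quiver $S$.

\begin{lemma}\label{deform}
There are polynomials $Q^\sharp_{ij}(u,v)=Q^\sharp_{ji}(v,u)\in\OO[u,v]$ lifting the $Q_{ij}$, with $Q_{ii}^\sharp=0$, and elements $u_x\in\m$ for $x\in S$, with the following properties. Let $x\neq y$ be vertices of $S$ of colours $i$ and $j$.
\begin{enumerate}
\item If $i=j$ then $u_x\neq u_y$.
\item If $x$ and $y$ are adjacent, then $Q^\sharp_{ij}$ vanishes at $(u_x,u_y)$ and neither of its partial derivatives does.
\item If $i\neq j$ and $x$ and $y$ are not adjacent, then $Q^\sharp_{ij}(u_x,u_y)\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
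We use induction on $|S|$. For a single vertex any lifts will do. Suppose the choices have been made for $S$, and attach a new vertex $y$ of colour $j$ to a vertex $x\in S$ of colour $i$.

By \eqref{eq:Q}, the polynomial $Q^\sharp_{ji}(u,u_x)\in\OO[u]$ reduces to a nonzero multiple of $u^{-a_{ji}}$. So it has exactly $-a_{ji}$ roots in $\m$, counted with multiplicity. The neighbours of $x$ of colour $j$ in $S$ give simple roots, and there are fewer than $-a_{ji}$ of them. Let $u_y$ be another root. The remaining vertices of colour $j$ in $S$ do not give roots, so (1) holds for $S\cup\{y\}$. The vanishing required in (2) also holds.

For each pair of colours $p<q$, interpolation gives $H_{pq}\in K[u,v]$ with the following values at the points $(u_z,u_{z'})$, where $z,z'\in S\cup\{y\}$ have colours $p,q$. If $z$ and $z'$ are adjacent, it vanishes and both partial derivatives are $1$. Otherwise its value is $1$. There are infinitely many $\epsilon\in K$ for which $\epsilon H_{pq}$ has coefficients in $\m$. For all but finitely many of them, $Q^\sharp_{pq}+\epsilon H_{pq}$ satisfies (2) and (3). Make this replacement, and the corresponding one for $Q^\sharp_{qp}$.
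\end{proof}

The homomorphism in the next proof is an instance of unfurling \cite{webster}. We construct it directly.

\begin{theorem}\label{specialise}
If $M$ is an $R_S$-module, then $\pi_*\ch M$ is effective.
\end{theorem}

\begin{proof}
Make the choices of Lemma \ref{deform}. We first choose series $\phi_x(z)\in K[[z]]$ with constant term $u_x$ and nonzero linear term, such that
\[
Q^\sharp_{\pi(x)\pi(y)}(\phi_x(z),\phi_y(z))=0
\]
for every edge $\{x,y\}$. To do so, take $u_x+z$ at one vertex and apply the implicit function theorem along the edges of the tree $S$. For $i<j$ put $P_{ij}=Q^\sharp_{ij}$ and $P_{ji}=1$. Then for vertices $x,y$ of different colours,
\begin{equation}\label{eq:unit}
P_{\pi(x)\pi(y)}(\phi_x(z),\phi_y(z'))\in p_{xy}(z,z')\,K[[z,z']]^\times.
\end{equation}

Let $M$ be an $R_S(\nu)$-module, with $\nu$ of height $n$. Let $\mathbb F$ be the direct sum of copies of the fraction field of $K[[z_1,\ldots,z_n]]$, with idempotents $e(\xx)$ indexed by the words of degree $\nu$. The group $S_n$ permutes the variables and the idempotents. The polynomial representation \cite[Proposition 3.12]{rouquier} embeds $R_S(\nu)$ in $\mathbb F\rtimes S_n$. The dots map to the $z_r$, and the crossings map to the elements $\psi_r$ with
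\[
\psi_re(\xx)=\begin{cases}
(z_r-z_{r+1})^{-1}(s_r-1)e(\xx)&\text{if }x_r=x_{r+1},\\
s_r\,p_{x_rx_{r+1}}(z_r,z_{r+1})e(\xx)&\text{otherwise}.
\end{cases}
\]
The subalgebra $\widehat R$ generated by $R_S(\nu)$ and $K[[z_1,\ldots,z_n]]$ is the completion of $R_S(\nu)$. It acts on $M$ because the dots are nilpotent.

Let $R^\sharp$ be the KLR algebra over $\OO$ of degree $\pi(\nu)$ with parameters $Q^\sharp$. Its polynomial representation is given by the same formulae, with $y_r$ and $P_{ij}$ in place of $z_r$ and $p_{xy}$. The substitution
\[
e(\jj)\mapsto\sum_{\pi(\xx)=\jj}e(\xx),\qquad y_r\mapsto\sum_\xx\phi_{x_r}(z_r)e(\xx)
\]
is $S_n$-equivariant, so it defines a homomorphism $R^\sharp\to\mathbb F\rtimes S_n$. We claim that its image lies in $\widehat R$. It is enough to consider $\tau_re(\xx)$, and there are three cases.

If $x_r=x_{r+1}=x$, then $\phi_x(z_r)-\phi_x(z_{r+1})$ is a unit times $z_r-z_{r+1}$, so $\tau_re(\xx)$ is a unit times $\psi_re(\xx)$. If $x_r\neq x_{r+1}$ have the same colour, then $s_re(\xx)=\psi_re(\xx)$, and $y_r-y_{r+1}$ maps to an invertible power series on both $e(\xx)$ and $e(s_r\xx)$. If they have different colours, then $\tau_re(\xx)$ is $\psi_re(\xx)$ times a unit by \eqref{eq:unit}. This proves the claim.

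Thus $R^\sharp$ acts on $M$, with character $\pi_*\ch M$. The $y_r$ need not act nilpotently, but their eigenvalues lie in $\m$. In particular they are integral over $\OO$. By the basis theorem, the $R^\sharp$-submodule $M_\OO$ generated by a $K$-basis of $M$ is finitely generated over $\OO$. As $\OO$ is a valuation ring, each $e(\jj)M_\OO$ is free of rank $\dim e(\jj)M$. So $M_\OO/\m M_\OO$ is a representation of $R(\pi(\nu))$ with character $\pi_*\ch M$. The characteristic polynomial of each $y_r$ reduces to a power of the variable, so the $y_r$ act nilpotently on it.
\end{proof}

\begin{example}
Suppose $a_{12}=-2$. A vertex $y$ of colour $2$ has two neighbours $x,x'$ of colour $1$. There is an $R_S$-module with character $[y,x,x']+[y,x',x]$. Its specialisation has character $2[2,1,1]=D(s_1s_2\w_2,\w_2)$.
\end{example}

\section{The unfolded seed}\label{sec:unfolded}

Let $\Gamma$ be a covering graph. Put
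\[
\VV=\{(x,t)\mid 1\leq t\leq m,\ \pi(x)=i_t\}.
\]
The elements with second coordinate $t$ form the $t$-th \emph{layer}. They are mutable if $t$ is. We make $\VV$ into a locally finite quiver. It has an arrow $(x,t^+)\to(x,t)$ when $t$ is mutable, and an arrow $(x,s)\to(y,t)$ when $x$ and $y$ are adjacent and $s<t<s^+<t^+$. As usual, $b_{vv'}$ is the number of arrows from $v$ to $v'$ minus the number in the other direction, and arrows between frozen vertices are ignored.

We attach the variable $\Delta_x(0,t)$ to the vertex $(x,t)$, and denote the result by $\widetilde\Sigma_0$. It is invariant under $\Aut(\Gamma)$. We also put $E_{(x,t)}=\Delta_x(t-1,t)$.

Partially order $\VV$ by the transitive closure of the relations $(y,s)<(x,t)$, where $s<t$ and $y$ is equal or adjacent to $x$. Every finite subset lies in a finite order ideal $F$. Listing $F$ layer by layer and taking first coordinates gives a word $\ii_F$ in $\Gamma$.

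When $\tilde w_{t-1}\alpha_x$ or $\tilde w_t\w_x$ is computed from right to left, only the reflections indexed by elements $\leq(x,t)$ act nontrivially. So for $(x,t)\in F$, these are the root and the weight which $\ii_F$ attaches to $(x,t)$. The root projects to $\beta_t$ by \eqref{eq:pairing}, so it is positive. Therefore $\ii_F$ is reduced.

Call $(x,t)$ \emph{$F$-mutable} if $(x,t^+)\in F$. All neighbours of such a vertex are $\leq(x,t^+)$, so they lie in $F$. The arrows at it are exactly those of the initial seed of $\ii_F$, as one sees from \eqref{eq:Bi}. Hence any finite sequence of mutations of $\widetilde\Sigma_0$ takes place in the cluster algebra of $\ii_F$ once $F$ is large enough. This allows us to use the following results in symmetric type.

\begin{theorem}\label{symmetric}
Let $\Gamma=\TT$.
\begin{enumerate}
\item The cluster algebra of $\ii_F$ is $\Z[E_v\mid v\in F]\subset\Sh(\TT)$. Its cluster variables are homogeneous of positive degree.
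\item Each $\Delta_x(a,b)$ is $1$ or a cluster variable of $\ii_F$, for $F$ large. If $a<b$ and $i_a=i_b=\pi(x)$, then
\[
\Delta_x(a-1,b-1)\Delta_x(a,b)=\Delta_x(a-1,b)\Delta_x(a,b-1)+\prod_{y}\Delta_y(a,b),
\]
the product being over the neighbours of $x$.
\item Each cluster variable of $\ii_F$ is the character of an $R_S$-module, for a finite subtree $S$.
\end{enumerate}
\end{theorem}

Parts (1) and (2) are in \cite[\S\S3 and 13]{gls}, with the integral form of (1) in \cite[\S11]{kkko}. Part (3) is the main theorem of \cite{kkko}, specialised at $q=1$.

If a mutable layer $t$ contains no arrows, we may mutate at all of its vertices simultaneously. We call this a \emph{layer mutation} and denote it by $\tilde\mu_t$. It is an involution, and it preserves local finiteness and invariance under $\Aut(\Gamma)$. We say that two seeds \emph{agree} on $Z\subset\VV$ if they have the same variable and the same arrows at each vertex of $Z$.

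\begin{lemma}\label{local}
Suppose that $\widetilde\Sigma'=\tilde\mu_{t_r}\cdots\tilde\mu_{t_1}\widetilde\Sigma$ and that $Z\subset\VV$ is finite. Then there are finite subsets $Z_p$ of the layers $t_p$, such that mutating $\widetilde\Sigma$ successively at $Z_1,\ldots,Z_r$ gives a seed which agrees with $\widetilde\Sigma'$ on $Z$. At step $p$, the vertices of $Z_p$ are pairwise nonadjacent, and have the same exchange relations as in the $p$-th layer mutation. If a finite subgroup of $\Aut(\Gamma)$ preserves $\widetilde\Sigma$ and $Z$, the $Z_p$ can be chosen invariant under it.
\end{lemma}

\begin{proof}
Work in the quiver obtained after $r-1$ layer mutations. Let $Z_r$ consist of the vertices of layer $t_r$ which lie in $Z$ or are adjacent to it. Let $Z'$ be the union of $Z$, $Z_r$ and the neighbours of $Z_r$. Mutation at any other vertex of layer $t_r$ has no effect on $Z$. The effect of the mutations at $Z_r$ depends only on the variables and arrows at $Z'$. Now apply induction on $r$ to the set $Z'$.
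\end{proof}

\section{Preprojective algebras with automorphism}\label{sec:preproj}

We recall the additive categorification of the cluster algebra of $\ii_F$, from \cite{birs} and \cite[\S2]{gls}. Let $\Lambda$ be the complex preprojective algebra of the finite subgraph of $\Gamma$ spanned by the letters of $\ii_F$, oriented by the order on $I$. There is a Frobenius category $\DD$ of finite dimensional $\Lambda$-modules, closed under quotients and extensions. Its indecomposable projective objects have simple socles.

Each seed has a rigid object $T=\bigoplus_{v\in F}T_v$ in $\DD$, where $T_v$ is projective exactly when $v$ is not $F$-mutable. Let $S_v$ be the simple top of the $\End(T)$-module $\Hom(T_v,T)$. We use the following facts.
\begin{enumerate}
\item[(a)] $\End(T)$ has finite global dimension. At the $F$-mutable vertices, its Gabriel quiver is the quiver of the seed, up to a global choice of direction.
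\item[(b)] If $v$ is $F$-mutable, then the exchange sequences at $v$ give a projective resolution of $S_v$ whose term in degree two is a sum of projectives indexed by neighbours of $v$.
\item[(c)] Every $X\in\DD$ has an exact sequence $0\to X\to T'\to T''\to0$ with $T',T''\in\operatorname{add}T$.
\end{enumerate}

We also use two facts about a finite dimensional complex algebra of finite global dimension. Its quiver has no loops \cite{igusa}. If $\Ext^2(S,S)=0$ for every simple module $S$, then its quiver has no $2$-cycles \cite[Proposition 3.11]{glsrigid}. Their use for equivariant objects follows Demonet \cite{demonet}.

\begin{proposition}\label{finiteorder}
Let $g\in\Aut(\Gamma)$ generate a finite group $G$, and suppose that each vertex of $\Gamma$ is fixed by $G$ or has trivial stabiliser. Let $\widetilde\Sigma$ be obtained from $\widetilde\Sigma_0$ by layer mutations. Then its quiver has no path $v\to v'\to gv$ with $v$ and $v'$ in different layers.
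\end{proposition}

\begin{proof}
Suppose there is such a path. The quiver is $G$-invariant and has no $2$-cycles, so neither $v$ nor $v'$ is fixed. Both therefore have trivial stabiliser.

Apply Lemma \ref{local} to $Z=Gv\cup Gv'$. Choose a finite $G$-invariant order ideal $F\supset Z$ for which all mutable vertices in $Z$ and in the $Z_p$ are $F$-mutable. Let $T$ be the object obtained by mutating at $Z_1,\ldots,Z_r$. The group $G$ acts on $\Lambda$, and it permutes the summands of the initial object as it permutes $F$. The same is true of $T$, since each $Z_p$ is invariant and mutations at nonadjacent vertices commute.

Let $E$ be the $\Lambda$-endomorphism algebra of $(\Lambda\rtimes G)\otimes_\Lambda T$. It is Morita equivalent to $\End(T)$, and $G$ acts on it by conjugation. We write $S_u$ also for its simple modules. The algebra $E\rtimes G$ has finite global dimension, and its extension groups are the $G$-invariants of those of $E$ \cite{rr}. Each of its simple modules restricts to a sum of modules $S_u$ from a single orbit. If $u$ and $u'$ have trivial stabilisers, then the induced modules $\overline S_u$ and $\overline S_{u'}$ are simple, and
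\begin{equation}\label{eq:shapiro}
\Ext^1_{E\rtimes G}(\overline S_u,\overline S_{u'})\cong\bigoplus_{h\in G}\Ext^1_E(S_u,S_{hu'}).
\end{equation}
Neither $E$ nor $E\rtimes G$ has a loop in its quiver. It follows that the quiver of $E$ has no arrow within a $G$-orbit. By (b), $\Ext^2_E(S_u,S_{hu})=0$ for every $F$-mutable $u$ and every $h\in G$.

Now suppose $T_u$ is projective, and hence injective, in $\DD$. An injective map from $T_u$ to an object of $\DD$ has its cokernel in $\DD$, so it splits. The radical of $\Hom(T_u,T)$ is therefore $\Hom(T_u/\soc T_u,T)$. Applying (c) to $T_u/\soc T_u$ and using that $T$ is rigid, we obtain a resolution
\[
0\to\Hom(T'',T)\to\Hom(T',T)\to\Hom(T_u,T)\to S_u\to0.
\]
A projective summand of $T''$ splits off from the sequence in (c), so we may assume that there is none. Thus $\Ext^2_E(S_u,S_{hu})=0$ in this case too.

We conclude that $\Ext^2(S,S)=0$ for every simple $E\rtimes G$-module $S$, so the quiver of $E\rtimes G$ has no $2$-cycles. But by (a) and \eqref{eq:shapiro}, our path gives a $2$-cycle between $\overline S_v$ and $\overline S_{v'}$.
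\end{proof}

\section{Cluster mutation}\label{sec:mutation}

From now on the covering graph is $\TT$, unless we say otherwise.

\begin{definition}
A quiver on $\VV$ is admissible if it has no arrows within a layer, and all arrows between any two given layers have the same direction.
\end{definition}

The initial quiver is admissible. If $\widetilde B$ is the matrix of a quiver invariant under a subgroup $H\subset\Aut(\TT)$, define a matrix $\widetilde B^H$ on the set of $H$-orbits by
\[
b^H_{Hv,Hv'}=\sum_{u\in Hv}b_{uv'}.
\]

\begin{lemma}\label{fold}
If $\widetilde B$ is admissible and $H$-invariant, then $(\tilde\mu_t\widetilde B)^H$ is obtained from $\widetilde B^H$ by mutating simultaneously at the orbits in layer $t$.
\end{lemma}

\begin{proof}
This is clear for the rows and columns in layer $t$. Any other entry $b_{uv'}$ changes by
\[
\sum_{z}\big([b_{uz}]_+[b_{zv'}]_+-[-b_{uz}]_+[-b_{zv'}]_+\big),
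\]
where $z$ runs over layer $t$. Sum this over $u\in Hv$, and then collect the $z$ into orbits. By admissibility, both summations commute with $[\,\cdot\,]_+$. The result is the change prescribed by \eqref{eq:matrixmutation}.
\end{proof}

\begin{theorem}\label{admissible}
Every sequence of layer mutations of $\widetilde\Sigma_0$ is defined and gives an admissible quiver.
\end{theorem}

\begin{proof}
Let $\widetilde B_0,\ldots,\widetilde B_r$ be the matrices along such a sequence, and assume that all but the last are admissible. The last mutation creates no arrow within a layer, since that would need a path of length two from a layer to itself.

Suppose that $\widetilde B_r$ has arrows in both directions between two layers. As $\Aut(\TT)$ is transitive on each layer, there is then a path $v\to v'\to v''$ with $v\neq v''$ in the same layer. By Lemma \ref{oneaut}, $v''=gv$ for an involution or a translation $g$. If $g$ is an involution, this contradicts Proposition \ref{finiteorder}.

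Suppose $g$ is a translation, and let $H$ be generated by $g^n$ for some large $n$. Then $\Gamma=\TT/H$ is a covering graph, and $g$ induces a free action of $\Z/n\Z$ on its vertices. The initial matrix of $\Gamma$ is $\widetilde B_0^H$. The matrices $\widetilde B_p^H$ have no nonzero entries within a layer, so by Lemma \ref{fold} they form a sequence of layer mutations for $\Gamma$.

Each vertex has finitely many neighbours in $\widetilde B_r$, and nontrivial elements of $H$ move every vertex of $\TT$ a distance at least $n$. So for large $n$, the entries of $\widetilde B_r^H$ between $Hv'$ and the orbits $Hv$, $Hgv$ are equal to the entries of $\widetilde B_r$ between $v'$ and $v$, $gv$. The path $Hv\to Hv'\to Hgv$ again contradicts Proposition \ref{finiteorder}.
\end{proof}

\begin{corollary}\label{total}
The matrix $B(\ii)$ is totally sign-skew-symmetric.
\end{corollary}

\begin{proof}
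Take $H=\Aut(\TT)$, whose orbits are the layers. Then $\widetilde B_0^H=B(\ii)$ by the definition of a covering graph. By Lemma \ref{fold} and Theorem \ref{admissible}, every iterated mutation of $B(\ii)$ is $\widetilde B^H$ for an admissible $\widetilde B$. For mutable $s$ and $t$, each of the conditions $b^H_{st}>0$ and $b^H_{ts}<0$ says that there are arrows from layer $s$ to layer $t$.
\end{proof}

\section{The cluster structure}\label{sec:structure}

Let $\widetilde\Sigma$ be obtained from $\widetilde\Sigma_0$ by layer mutations, and let $X_v$ be its variables. By invariance under $\Aut(\TT)$, the element
\[
X_t=\pi_*X_{(x,t)}\in\Sh(I)
\]
does not depend on $x$. Here $X_{(x,t)}$ lies in $\Sh(\TT)$ by Lemma \ref{local} and Theorem \ref{symmetric}(1). Let $\Sigma$ consist of these elements and the matrix $\widetilde B^{\Aut(\TT)}$. We call $\Sigma$ a \emph{folded seed}.

\begin{proposition}\label{folded}
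The folded seeds are the seeds obtained by mutation from the initial seed of $\ii$. Their variables are effective, have positive degree and lie in $\Z[N(w)]$. For every folded seed, $\Z[N(w)]\subset\LL(\Sigma)$.
\end{proposition}

\begin{proof}
Each $X_v$ is a cluster variable of some $\ii_F$, by Lemma \ref{local}. So Theorems \ref{symmetric} and \ref{specialise} show that $X_t$ is nonzero, effective and of positive degree. Since $\pi_*E_{(x,t)}=E_t$ by Lemma \ref{pushminors}, it lies in $\Z[N(w)]$.

Fix $v\in\VV$ and choose $F$ such that $E_v$ is a cluster variable of $\ii_F$. Apply Lemma \ref{local} to the reversed sequence of layer mutations, from $\widetilde\Sigma$ to $\widetilde\Sigma_0$, with $Z=F$. It shows that $E_v$ is reached from $\widetilde\Sigma$ by finitely many mutations, all of whose variables are nonzero. By the Laurent phenomenon, the product of $E_v$ with a monomial in the mutable variables of $\widetilde\Sigma$ is an integer polynomial in the variables of $\widetilde\Sigma$. Applying $\pi_*$ gives $\Z[N(w)]\subset\LL(\Sigma)$.

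In particular $X_1,\ldots,X_m$ are algebraically independent, by Lemma \ref{generators}. Folding $\widetilde\Sigma_0$ gives the initial seed of $\ii$, by Lemma \ref{pushminors}. By admissibility, $\pi_*$ sends the exchange relation at $(x,t)$ to \eqref{eq:exchange}. Together with Lemma \ref{fold}, this shows that layer mutation induces mutation of folded seeds.
\end{proof}

The two monomials in \eqref{eq:exchange} are coprime and have the same positive degree. Their sum is thus not a unit in any Laurent polynomial ring. The argument for the next lemma is that of \cite{glsfactorial}.

\begin{lemma}\label{prime}Every cluster variable is prime in both $\Z[N(w)]$ and $\Sh(I)$. For each folded seed and each mutable $t$, no two of $X_1,\ldots,X_m,X_t'$ are associates. The upper cluster algebra is $\Z[N(w)]$.
\end{lemma}

\begin{proof}
Let $f$ be a factor of $X_s$ in $\Cx[E_1,\ldots,E_m]$. This ring consists of Laurent polynomials in $X_1,\ldots,X_m$, so $f$ is a scalar multiple of a Laurent monomial. The exponents of the frozen variables are nonnegative by Proposition \ref{folded}. So is the exponent of a mutable $X_t$, because $f$ is also a Laurent polynomial in the cluster mutated at $t$. The same applies to $X_s/f$, so one of the two factors is constant.

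Hence $X_s$ is prime in $\Cx[E_1,\ldots,E_m]$, and so in $\Sh(I)$ by Lemma \ref{generators}. It is not divisible by an integer greater than one in $\LL(\Sigma)$, so it is prime in $\Z[N(w)]$. The second claim follows from algebraic independence and \eqref{eq:exchange}.

Write an element of the upper cluster algebra as a reduced fraction over $\Z[N(w)]$. Up to sign, its denominator is a monomial in the mutable variables of $\Sigma$. It is also such a monomial for the seed mutated at $t$, so it does not involve $X_t$. This holds for every $t$, so the denominator is a unit.
\end{proof}

\begin{lemma}\label{rootvectors}
Each $E_t$ is a cluster variable.
\end{lemma}

\begin{proof}
We begin with a criterion for recognising exchange relations. Suppose that $X_tY=f$, where $Y\in\Z[N(w)]$ and $f$ is an irreducible sum of two distinct monomials in the other variables of a folded seed $\Sigma$. Since $Y\in\LL(\Sigma)$, the vertex $t$ is mutable. Since $Y$ is a Laurent polynomial in the cluster mutated at $t$, the right hand side of \eqref{eq:exchange} divides $f$. The two are therefore equal, and $Y=X_t'$.

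By Theorem \ref{symmetric} and Lemma \ref{pushminors}, all $\Delta_j(a,b)$ lie in $\Z[N(w)]$, and for $a<b$ with $i_a=i_b=i$ we have
\begin{equation}\label{eq:tsystem}
\Delta_i(a-1,b-1)\Delta_i(a,b)=\Delta_i(a-1,b)\Delta_i(a,b-1)+\prod_{j\neq i}\Delta_j(a,b)^{-a_{ji}}.
\end{equation}
We follow the mutation sequence of \cite[\S13]{gls}. We claim that for each $a$, the elements $\Delta_{i_b}(a,b)$ with $a<b\leq m$ are distinct members of one cluster. For $a=0$ this is the initial cluster.

Assume the claim for $a-1$. Put $i=i_a$, and let $a=b_0<\cdots<b_p$ be the positions of $i$ in $\ii$ from $a$ onwards. For $j\neq i$ we have $\Delta_j(a,b)=\Delta_j(a-1,b)$, which is $1$ or a member of the current cluster. For $l=1,\ldots,p$ in turn, we replace
\[
\Delta_i(a-1,b_{l-1})=\Delta_i(a-1,b_l-1)\qquad\text{by}\qquad\Delta_i(a,b_l).
\]
At this moment $\Delta_i(a-1,b_l)$ is still in the cluster, and $\Delta_i(a,b_l-1)=\Delta_i(a,b_{l-1})$ is $1$ or has just been introduced. So the right hand side of \eqref{eq:tsystem} for $b=b_l$ is a sum of two coprime monomials in the other variables. It has degree one in $\Delta_i(a-1,b_l)$, so it is irreducible. By our criterion the replacement is a mutation. This proves the claim, and the lemma follows since $E_t=\Delta_{i_t}(t-1,t)$.
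\end{proof}

\section{Simple modules}\label{sec:simple}

Every cluster monomial is effective, by Proposition \ref{folded}. This holds for every reduced word.

\begin{lemma}\label{initial}
Every monomial in the initial cluster is the character of a simple module.
\end{lemma}

\begin{proof}
We use induction on $m$, the case $m=0$ being clear. Let $z=\prod_t\Delta_{i_t}(0,t)^{n_t}$ and put
\[
\la=\sum_tn_t\w_{i_t},\qquad\mu=\sum_tn_tw_t\w_{i_t},\qquad i=i_1,\qquad c=-\langle h_i,\mu\rangle.
\]
Since $s_iw_t<w_t$, each $\langle h_i,w_t\w_{i_t}\rangle$ is nonpositive. By \eqref{eq:strip} and the Leibniz rule,
\[
\partial_i^{(c)}z=\prod_{t\geq2}D(s_iw_t\w_{i_t},\w_{i_t})^{n_t}.
\]
This is a monomial in the initial cluster of $(i_2,\ldots,i_m)$, so it is the character of a simple module.

Let $M$ have character $z$, and let $L$ be a composition factor of $M$. No word in $z$ begins with more than $\langle h_j,\la\rangle$ copies of a letter $j$, so the same is true of $\ch L$. By Lemma \ref{characters}(3), $\ch L$ is then a nonzero linear form on $V(\la)_\mu$. As $V(\la)$ is integrable, we have $V(\la)_\mu=f_i^cV(\la)_{\mu+c\alpha_i}$. Therefore $\partial_i^{(c)}\ch L\neq0$.

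By Lemma \ref{characters}(1), we have written $\partial_i^{(c)}z$ as a sum of nonzero effective elements, one for each composition factor of $M$. By Lemma \ref{characters}(2) there is only one summand.
\end{proof}

\begin{theorem}\label{simple}
Every cluster monomial is the character of a simple module.
\end{theorem}

\begin{proof}
By Lemma \ref{initial}, it is enough to assume this for a seed $\Sigma$ and prove it for the seed mutated at $t$. Write \eqref{eq:exchange} as $X_tX_t'=U+V$. Let $z=Y(X_t')^n$, where $Y$ is a monomial in the $X_s$ with $s\neq t$. Let $L$ be a composition factor of a module with character $z$.

We have $X_t^nz=Y(U+V)^n$, and each monomial $YU^rV^{n-r}$ is the character of a simple module. Both $X_t^n\ch L$ and $X_t^n(z-\ch L)$ are effective. So by Lemma \ref{characters}(2),
\[
X_t^n\ch L=Y\,f(U,V)
\]
for a nonzero homogeneous polynomial $f$ of degree $n$ with coefficients in $\N$.

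Factor $f$ into linear forms over $\Cx$. By Lemma \ref{prime}, the prime $X_t$ of $\Sh(I)$ divides $U+V$ exactly once, and divides none of $U$, $V$ and $Y$. It therefore divides no linear form in $U$ and $V$ other than the multiples of $U+V$. As $X_t^n$ divides $f(U,V)$, we must have $f=c(U+V)^n$, where $c$ is a positive integer. Thus $\ch L=cz$. Comparing dimensions gives $c=1$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

\begin{proof}[Proof of Theorem \ref{main}]
Part (1) follows from Corollary \ref{total}, Proposition \ref{folded} and Lemmas \ref{prime} and \ref{rootvectors}. Part (2) is Theorem \ref{simple}. In particular the simple modules $L_t$ used to define $\CC_w$ exist.

The character map is injective on $K_0(\CC_w)$, and its image contains $\Z[N(w)]$. Conversely, let $L$ be a simple object of $\CC_w$. Since induction is exact, $L$ is a composition factor of an induction product $M$ of copies of the $L_t$. Let $\Sigma$ be any seed. There is a monomial $Y$ in its mutable variables such that $Y\ch M$ is a polynomial in its cluster. By part (2) and Lemma \ref{characters}(2), every composition factor of a module with character $Y\ch M$ has a monomial in this cluster as its character. Hence $Y\ch L$ is a sum of such monomials, and $\ch L\in\LL(\Sigma)$. This holds for all $\Sigma$, so $\ch L\in\Z[N(w)]$ by Lemma \ref{prime}.
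\end{proof}

The simple objects of $\CC_w$ thus give a basis of $\Z[N(w)]$ with nonnegative structure constants. The proof shows that its elements have nonnegative Laurent expansions in every cluster. This basis may depend on $k$ and on the $Q_{ij}$, but it always contains the cluster monomials. The corresponding modules are real, meaning that $L\circ L$ is simple, because the square of a cluster monomial is a cluster monomial.

Recall that a square sign-skew-symmetric matrix is acyclic if its index set can be ordered so that $b_{st}\geq0$ whenever $s<t$.

\begin{corollary}\label{acyclic}
\begin{enumerate}
\item For any generalised Cartan matrix and any word, reduced or not, the square matrix obtained by restricting \eqref{eq:Bi} to the mutable vertices is totally sign-skew-symmetric.
\item Every acyclic sign-skew-symmetric matrix is the mutable part of the exchange matrix of a cluster algebra with a monoidal categorification.
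\end{enumerate}
\end{corollary}

\begin{proof}
Adjoin a node $0$ with $a_{0j}=a_{j0}=-2$ for all $j$. The new Weyl group is the free product of $W$ and $\langle s_0\rangle$. For any word $(j_1,\ldots,j_m)$ in $I$, the word $(j_1,0,j_2,0,\ldots,0,j_m)$ is then reduced. The matrix in (1) is a principal submatrix of the mutable part of its matrix, so (1) follows from Corollary \ref{total}.

For (2), let $(b_{st})$ be indexed by $\{1,\ldots,n\}$ with $b_{st}\geq0$ for $s<t$. Put $a_{st}=-|b_{st}|$ for $s\neq t$, and adjoin the node $0$ as before. The word $\ii=(1,\ldots,n,0,1,\ldots,n)$ is reduced, and by \eqref{eq:Bi} the mutable part of $B(\ii)$ is $(b_{st})$. Now apply Theorem \ref{main}.
\end{proof}

\end{document}
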